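\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremalph}{Theorem}
\renewcommand\thetheoremalph{\Alph{theoremalph}}
\newtheorem*{TheoremBprime}{Theorem B'}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim}{Claim}

\def\cB{\mathcal{B}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cQ{\mathcal{Q}}\def\cV{\mathcal{V}}
\def\Leb{\operatorname{Leb}}
\def\e{\varepsilon}

\begin{document}

\title{Zero center exponents of partially hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider partially hyperbolic attractors of $C^2$ diffeomorphisms with one-dimensional center, with no assumption of genericity, bunching, accessibility or volume preservation.

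When the strong unstable lamination is minimal, we prove that one Gibbs u-state with zero center exponent forces Lebesgue almost every point to have zero center exponent. It follows that the center exponent is almost everywhere constant, and that its sign is the sign of the smallest exponent of a Gibbs u-state.

Without minimality, we prove that the expansion times along the center are either non-integrable or have exponential tails. This fails in class $C^{1+\alpha}$ for every $\alpha<1$.

We derive consequences on exponential mixing, on large deviations, and on the continuity of the center exponent in the $C^1$ topology.
\end{abstract}

\section{Introduction}

The statistics of an orbit of a diffeomorphism $f$ of a closed manifold $M$ are recorded by its \emph{empirical measures}
$$m_{x,n}:=\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}$$
and by the set $\cM(x)$ of their limits. The \emph{basin} of a measure $\mu$ is the set $\{x:\cM(x)=\{\mu\}\}$, and $\mu$ is \emph{physical} if its basin has positive volume.

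Near a partially hyperbolic attractor, the limits of the empirical measures of almost every point are \emph{Gibbs u-states}: invariant probability measures whose conditional measures along the strong unstable leaves are absolutely continuous~\cite{PeS,BDV,CYZ}. Much is known when the center exponents of all the Gibbs u-states are negative (\emph{mostly contracting} center~\cite{BV}), or all positive (\emph{mostly expanding} center~\cite{AV,Y1,Y2}). More general conditions that exclude zero exponents are treated in~\cite{HYY,CM}.

These hypotheses involve every Gibbs u-state, including those that no set of positive volume sees. What one observes is the center exponent of Lebesgue typical points, and Alves, Bonatti and Viana~\cite{ABV} build physical measures from its positivity alone. A priori, such a physical measure could contain in its support a Gibbs u-state with zero exponent, which would play the role of the indifferent fixed point of an intermittent map. We show that in class $C^2$ this does not happen on minimal attractors with one-dimensional center.

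\subsection{The center exponent of minimal attractors}

Throughout the paper, $\Lambda$ is an \emph{attracting set}: $\Lambda=\bigcap_{n\geq0}f^n(U)$ for an open set $U$ with $f(\overline U)\subset U$. Its basin is $\cB=\bigcup_{n\geq 0}f^{-n}(U)$. We assume that $\Lambda$ has a partially hyperbolic splitting
\begin{equation}\label{e.split}
T_\Lambda M=E^{ss}\oplus E^c\oplus E^{uu},\qquad \dim(E^c)=1,
\end{equation}
with non-trivial extremal bundles. The bundle $E^{cs}=E^{ss}\oplus E^c$ extends to $\cB$. Crovisier, Yang and Zhang~\cite{CYZ} proved that, when $f$ is $C^{1+\alpha}$, the limit
$$\lambda^c(x):=\lim_{n\to+\infty}\frac1n\log\|Df^n|_{E^{cs}(x)}\|$$
exists for Lebesgue almost every $x\in\cB$, and that almost every $x$ with $\lambda^c(x)\neq0$ lies in the basin of an ergodic hyperbolic physical measure. Our first result tells which sign occurs.

A \emph{u-laminated set} is a non-empty compact invariant subset of $\Lambda$ which is a union of strong unstable leaves. We say that $\Lambda$ is \emph{u-minimal} if it has no proper u-laminated subset. This holds, for instance, when every strong unstable leaf is dense in $\Lambda$. We write $\lambda^c(\mu)$ for the integrated center exponent of an invariant measure $\mu$. An \emph{expanding SRB measure} is an ergodic measure $\nu$ on $\Lambda$ with $\lambda^c(\nu)>0$ whose conditional measures along its Pesin unstable manifolds are absolutely continuous.

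\begin{theoremalph}\label{thm.A}
Let $f$ be a $C^2$ diffeomorphism and $\Lambda$ be a u-minimal attracting set with a splitting~\eqref{e.split}. Let $\lambda_{\min}$ be the smallest center exponent of a Gibbs u-state on $\Lambda$. Then $\lambda^c(x)$ is equal to a constant $\lambda$ for Lebesgue almost every $x\in\cB$, and $\lambda$ has the same sign as $\lambda_{\min}$. More precisely:
\begin{enumerate}
\item If $\lambda_{\min}<0$, there is a unique Gibbs u-state, and its basin has full volume in $\cB$.
\item If $\lambda_{\min}>0$, there is a unique expanding SRB measure, and its basin has full volume in $\cB$.
\item If $\lambda_{\min}=0$, there is no expanding SRB measure. For Lebesgue almost every $x\in\cB$ and every $\mu\in\cM(x)$, almost every ergodic component of $\mu$ has zero center exponent.
\end{enumerate}
\end{theoremalph}

The first two items follow from known arguments~\cite{BV,ABV,CYZ}. The third one is new. It says that a single Gibbs u-state with zero exponent, however singular along the center, determines the exponent of almost every orbit. In particular, if exactly one Gibbs u-state has zero exponent, then its basin has full volume in $\cB$, whatever the other Gibbs u-states may be.

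When $\Lambda=M$, either of the two strong foliations can be used.

\begin{Corollary}\label{c.mostly}
Let $f$ be a $C^2$ diffeomorphism with a splitting~\eqref{e.split} over $M$, and assume that one of its strong foliations is minimal. If $\lambda^c(x)>0$ on a set of positive volume, then $f$ has mostly expanding center.
\end{Corollary}

By J.~Yang's results~\cite{Y1,Y2}, all the $C^{1+\alpha}$ diffeomorphisms that are $C^1$-close to $f$ then have mostly expanding center, and the physical measures of some iterate of $f$ have exponential decay of correlations for H\"older observables.

The conclusion of Corollary~\ref{c.mostly} was known for volume preserving diffeomorphisms, even in class $C^{1+\alpha}$, under accessibility~\cite{Y1} or under minimality of the strong stable foliation~\cite{Z}. In that case the volume is a Gibbs u-state of $f^{-1}$ with negative center exponent, a fact which has no counterpart for dissipative systems. Regarding the minimality assumption, Crovisier and Potrie~\cite{CP} found a $C^1$ open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center in which every transitive non-Anosov diffeomorphism has both strong foliations minimal.

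\begin{Remark}
We do not decide whether the empirical measures converge when several Gibbs u-states have zero exponent. Without minimality they may diverge almost everywhere~\cite[Theorem B]{CYZ}. For the existence of physical measures near the time-one maps of generic conservative three-dimensional Anosov flows, see~\cite{TZ}.
\end{Remark}

\subsection{Expansion times along the center}

The statistical properties of a non-uniformly expanding system are usually derived from the tails of the time that orbits need in order to expand. Polynomial tails are treated in~\cite{AP2}, and stretched exponential ones in~\cite{AL}. For $a>1$ and $x\in\cB$, we set
$$T_a(x):=\inf\big\{n\geq0:\ \|Df^n|_{E^{cs}(x)}\|>a\big\}.$$
The next result needs no minimality. It shows that there is no intermediate regime between non-integrable tails and exponential tails.

\begin{theoremalph}\label{thm.B}
Let $f$ be a $C^2$ diffeomorphism and $\Lambda$ be an attracting set with a splitting~\eqref{e.split}. The following properties are equivalent.
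\begin{enumerate}
\item There is a neighborhood of $\Lambda$ on which every function $T_a$ is Lebesgue integrable.
\item Every Gibbs u-state on $\Lambda$ has positive center exponent.
\item There are a neighborhood $U$ of $\Lambda$ and constants $C,c>0$ such that
$$\Leb\big\{x\in U:\ \|Df^n|_{E^{cs}(x)}\|\leq e^{cn}\big\}\leq Ce^{-cn}\quad\text{for all } n\geq 0.$$
\end{enumerate}
\end{theoremalph}

The new implication is $(1)\Rightarrow(2)$. Both it and Theorem~\ref{thm.A} follow from a localized statement, Theorem~B' in Section~\ref{s.growth}.

\begin{Remark}
Theorem~\ref{thm.B} is false in class $C^{1+\alpha}$, $0<\alpha<1$. Take the intermittent solenoid of~\cite{AP1}, which fibers over a circle map behaving like $t\mapsto t+t|t|^{\alpha}$ at an indifferent fixed point. Multiply it by a linear Anosov map of $\mathbb T^2$ with stronger rates. The times $T_a$ have tails $O(n^{-1/\alpha})$ and are integrable, whereas the torus over the indifferent point carries a Gibbs u-state with zero exponent.
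\end{Remark}

It is classical that in class $C^2$ an indifferent fixed point can prevent the existence of a finite absolutely continuous or SRB measure; see Pianigiani~\cite{Pi} for interval maps and Hu and Young~\cite{HY} for almost Anosov diffeomorphisms. Our results extend this phenomenon from a fixed point to an arbitrary Gibbs u-state. Such a measure may have full support, there is no local model for the dynamics near it, and the center derivative along its orbits may be unbounded.

\subsection{Large deviations and continuity}

Theorem~\ref{thm.A} makes the center exponent a stable quantity, even when it vanishes and no physical measure is known.

\begin{theoremalph}\label{thm.C}
Let $f$, $\Lambda$ and $\lambda$ be as in Theorem~\ref{thm.A}.
\begin{enumerate}
\item There is a neighborhood $U$ of $\Lambda$ such that, for every $\e>0$, the volume of
$$\Big\{x\in U:\ \Big|\frac1n\log\|Df^n|_{E^{cs}(x)}\|-\lambda\Big|\geq\e\Big\}$$
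decays exponentially with $n$.
\item Assume that $\Lambda=M$ and let $\e>0$. Then for every $C^1$ diffeomorphism $g$ that is $C^1$-close enough to $f$ and for Lebesgue almost every $x$, all the limit values of $\frac1n\log\|Dg^n|_{E^c_g(x)}\|$ belong to $(\lambda-\e,\lambda+\e)$.
\end{enumerate}
\end{theoremalph}

\subsection*{Organization of the paper}
Section~\ref{s.prelim} fixes the notation and lists the known results that we use. Section~\ref{s.distortion} gives a distortion estimate and builds nested partitions of the strong unstable leaves. Section~\ref{s.volume} shows that the orbits whose center derivatives sum to at most $D$ are followed by a layer of thickness of order $1/D$ in a center-unstable disc. Hence, when the expansion times are integrable on the disc, orbits can avoid both expansion and a sum larger than $D$ only for an average time $o(D)$. Section~\ref{s.growth} turns this into a positive exponent, by stopping each orbit when the sum crosses a random threshold, and proves Theorem~\ref{thm.B}. Section~\ref{s.minimal} proves Theorems~\ref{thm.A} and~\ref{thm.C} and Corollary~\ref{c.mostly}.

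\section{Preliminary}\label{s.prelim}

From now on $f$ is $C^2$, the set $\Lambda$ is attracting with a splitting~\eqref{e.split}, and $u=\dim(E^{uu})$. The letter $C$ denotes constants that may change from line to line. They never depend on the time, nor on the parameters $A$ and $D$ introduced below.

\subsection{Partial hyperbolicity on the basin}

The bundles $E^{ss}\subset E^{cs}$ extend to continuous invariant bundles over $\cB$. We give their quotients the quotient Euclidean norms. For $x\in\cB$ and $n\geq0$, we denote by
\begin{itemize}
\item $e^{S_n(x)}$ the norm of the map induced by $Df^n(x)$ on the line $E^{cs}/E^{ss}$;
\item $J^u_n(x)$ the Jacobian of the map induced on $TM/E^{cs}$;
\item $J^{cu}_n(x)$ the Jacobian of the map induced on $TM/E^{ss}$.
\end{itemize}
Then $J^{cu}_n=J^u_n\,e^{S_n}$. The function $S_n$ is the Birkhoff sum of the continuous function $\varphi=S_1$, and $\lambda^c(\mu)=\int\varphi\,d\mu$ for every invariant measure $\mu$ on $\Lambda$. For $A\geq0$, we also set
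$$Z_n(x):=\sum_{k=0}^ne^{S_k(x)},\qquad \tau_A(x):=\inf\{n\geq0:\ S_n(x)>A\}.$$

Let $X\subset\cB$ be a compact set with $\Lambda\subset X$ and $f(X)\subset X$. Every compact subset of $\cB$ lies in such a set, and we always take $X$ large enough to contain the finitely many compact sets under consideration. Partial hyperbolicity gives $\theta\in(0,1)$ such that the following holds for $x\in X$ and $n\geq0$.
\begin{itemize}
\item[(P1)] For $E=E^{ss}$ and for $E=E^{cs}$, the norm of $Df^n|_{E(x)}$ is at most $C\theta^n$ times the conorm of the map induced on $T_xM/E(x)$.
\item[(P2)] The norm of $Df^n|_{E^{cs}(x)}$ and the conorm of the map induced on $T_xM/E^{ss}(x)$ are both equal to $e^{S_n(x)}$ up to a factor $C$. Moreover
$$\|Df^n|_{E^{ss}(x)}\|\leq C\theta^n\min(1,e^{S_n(x)}).$$
\end{itemize}
By (P2), the functions $T_a$ are all integrable on a subset of $X$ if and only if the functions $\tau_A$ are.

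A \emph{cu-disc} is a compact embedded $C^1$ disc $\Delta\subset\cB$ of dimension $u+1$ that is transverse to $E^{ss}$. We write $\Leb_\Delta$ for its volume. By (P1), the discs $f^n(\Delta)$, $n\geq0$, are uniformly transverse to $E^{ss}$. Hence, with constants depending on $\Delta$:
\begin{itemize}
\item[(P3)] For $w\in\Delta$, the Jacobian of $Df^n|_{T_w\Delta}$ is equal to $J^{cu}_n(w)$ up to a factor $C$, and
$$\|Df^{k-n}|_{T_{f^n(w)}f^n(\Delta)}\|\leq Ce^{S_k(w)-S_n(w)}\quad\text{for } 0\leq k\leq n.$$
\end{itemize}

For $y\in\Lambda$, we denote by $\cF^u(y)\subset\Lambda$ and $\cF^s(y)\subset\cB$ the strong unstable and strong stable leaves, and by $\cF^u_r(y)$ and $\cF^s_r(y)$ the closed balls of radius $r$ about $y$ in these leaves. The distance and the volume along the strong unstable leaves are written $d^u$ and $\Leb^u$.

\subsection{Gibbs u-states and limit measures}

Let $\cG^u$ be the set of Gibbs u-states on $\Lambda$. Let $\cG^{cu}$ be the set of invariant probability measures on $\Lambda$ such that $h_\mu(f)\geq\int\log J^{cu}_1\,d\mu$. We set $\cG=\cG^u\cap\cG^{cu}$.
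\begin{itemize}
\item[(G1)] The set $\cG^u$ is non-empty, compact and convex, and it contains almost every ergodic component of its elements. The support of a Gibbs u-state is u-laminated. If $\mu\in\cG^u$ is ergodic, then for $\mu$-almost every $y$, $\Leb^u$-almost every point of $\cF^u(y)$ is in the basin of $\mu$. See~\cite[Section 11.2]{BDV}.
\item[(G2)] The set $\cG^{cu}$ is convex and compact, since the entropy is affine and is upper semi-continuous on $\Lambda$~\cite{DFPV}.
\item[(G3)] For Lebesgue almost every $x\in\cB$ one has $\cM(x)\subset\cG$~\cite[Theorems C and F]{CYZ}.
\item[(G4)] Let $\cK$ be $\cG^u$ or $\cG^{cu}$, let $\psi\colon M\to\mathbb R$ be continuous and let $\e>0$. The volume of
$$\Big\{x\in U:\ \int\psi\,dm_{x,n}\geq\max_{\mu\in\cK}\int\psi\,d\mu+\e\Big\}$$
decays exponentially with $n$~\cite[Theorems D and G]{CYZ}. The choice of the attracting neighborhood $U$ does not matter, since its large iterates lie in any given neighborhood of $\Lambda$.
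\end{itemize}

\subsection{Expanding SRB measures}

Let $\nu$ be an ergodic measure on $\Lambda$ with $\lambda^c(\nu)>0$. Its Pesin unstable manifolds $W^u(x)$ are contained in $\Lambda$ and are tangent to $E^c\oplus E^{uu}$.
\begin{itemize}
\item[(S1)] The measure $\nu$ is an expanding SRB measure if and only if $h_\nu(f)=\int\log J^{cu}_1\,d\nu$~\cite{LS,LY}.
\item[(S2)] In this case, there is a measurable partition $\xi$ subordinate to $W^u$ with the following properties, for $\nu$-almost every $x$. Every compact subset of $W^u(x)$ lies in the atom of $f^m\xi$ containing $x$, for some $m\geq0$. The conditional measure on this atom has a density which is the restriction of a positive continuous function on $W^u(x)$. See~\cite{LS} and~\cite[Corollary 6.1.4]{LY}.
\item[(S3)] The basin of an expanding SRB measure coincides, up to a set of zero volume, with an open invariant set $O(\nu)$ that meets the support of $\nu$~\cite[Proposition 6.1]{CYZ}. In particular $\nu$ is physical, so $\nu\in\cG$ by (G3).
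\end{itemize}

\section{Distortion and partitions of the unstable leaves}\label{s.distortion}

\subsection{A distortion estimate}

The invariant bundles are in general only H\"older continuous. Nevertheless, the sums $S_n$ behave like Birkhoff sums of a Lipschitz function. This use of the domination goes back to Pujals and Sambarino~\cite{PuS}. It is the only step of our argument for which $C^{1+\alpha}$ regularity would not be enough.

\begin{Lemma}\label{l.distortion}
For $x,y\in X$ and $n\geq0$, the three numbers
$$\Big|\log\frac{J^u_n(x)}{J^u_n(y)}\Big|,\qquad\Big|\log\frac{J^{cu}_n(x)}{J^{cu}_n(y)}\Big|,\qquad|S_n(x)-S_n(y)|$$
are at most $C\big(1+\sum_{k=0}^nd(f^k(x),f^k(y))\big)$.
\end{Lemma}

\begin{proof}
Let $E$ be $E^{cs}$ or $E^{ss}$, and let $P_k(x)=Df^k(E(x)^\perp)$. By (P1), the planes $P_k(x)$, for $x\in X$ and $k\geq0$, make an angle larger than some $\alpha>0$ with $E$.

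The planes complementary to $E(x)$ form an affine space modeled on the linear maps from $T_xM/E(x)$ to $E(x)$. The map $Df^n$ acts affinely on these spaces and, by (P1), its linear part has norm at most $C\theta^n$. Fix a Riemannian distance on the Grassmann bundle of $M$. There is then $N\geq1$ such that $Df^N$ divides by at least $2$ the distance between any two such planes which lie over the same point of $X$ and make an angle at least $\alpha/2$ with $E$. Moreover, since $f$ is $C^2$, the action of $Df^N$ on the Grassmann bundle is Lipschitz.

Set $d_k=d(f^k(x),f^k(y))$, and let $\beta_k$ be the distance between $P_k(x)$ and $P_k(y)$. Suppose that $d_k$ is small. The parallel transport of $P_k(y)$ to $f^k(x)$ is within distance $Cd_k$ of $P_k(y)$, and it makes an angle at least $\alpha/2$ with $E$. Comparing both $P_k(x)$ and $P_k(y)$ with this plane gives
$$\beta_{k+N}\leq\tfrac12\beta_k+Cd_k.$$
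When $d_k$ is not small, this inequality holds because the Grassmann bundle is bounded. Summing over $k$ gives $\sum_{k=0}^n\beta_k\leq C(1+\sum_{k=0}^nd_k)$.

The logarithm of the Jacobian of $Df|_P$ is a Lipschitz function of the plane $P$. The Jacobian of $Df^n|_{P_0(x)}$ is equal, up to a bounded factor, to $J^u_n(x)$ when $E=E^{cs}$ and to $J^{cu}_n(x)$ when $E=E^{ss}$. This gives the first two bounds. The third one follows from $e^{S_n}=J^{cu}_n/J^u_n$.
\end{proof}

\begin{Corollary}\label{c.stable}
Fix $R>0$. For $y\in\Lambda$, $z\in\cF^s_R(y)$ and $n\geq0$, one has
$$|S_n(y)-S_n(z)|\leq C,\qquad\Big|\log\frac{J^{cu}_n(y)}{J^{cu}_n(z)}\Big|\leq C,$$
$$d(f^n(y),f^n(z))\leq C\theta^n\min(1,e^{S_n(y)}).$$
\end{Corollary}

\begin{proof}
By (P2) one has $d(f^k(y),f^k(z))\leq C\theta^k$, so Lemma~\ref{l.distortion} gives the first two bounds. With (P2) again, they imply $\|Df^n|_{E^{ss}(w)}\|\leq C\theta^ne^{S_n(y)}$ for every $w\in\cF^s_R(y)$. Integrating along a path from $y$ to $z$ gives the last bound.
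\end{proof}

\subsection{Nested partitions}

In this subsection we assume that
\begin{equation}\label{e.ten}
f\text{ expands the distance $d^u$ by a factor at least }10.
\end{equation}
A \emph{filtration of length $N$} on a strong unstable leaf $F\subset\Lambda$ is a sequence $\cQ_0,\dots,\cQ_N$ of countable Borel partitions of $F$, each one refining the previous one, such that every atom $Q\in\cQ_n$ satisfies
$$\cF^u_{1/4}(z)\subset f^n(Q)\subset\cF^u_2(z)\quad\text{for some } z\in f^n(F).$$
The next construction is a finite version of Christ's dyadic cubes~\cite{Ch}.

\begin{Lemma}\label{l.filtration}
Every strong unstable leaf has filtrations of any length.
\end{Lemma}

\begin{proof}
For $0\leq n\leq N$, choose a maximal subset $\Sigma_n$ of $f^n(F)$ whose points are at mutual $d^u$-distance at least $1$. Let $\pi_n\colon f^n(F)\to\Sigma_n$ be a Borel map sending each point to a nearest point of $\Sigma_n$. It moves points by less than $1$. For $y\in F$, define
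$$p_N(y)=\pi_N(f^N(y)),\qquad p_n(y)=\pi_n\big(f^{-1}(p_{n+1}(y))\big)\quad\text{for } n<N.$$
Let $\cQ_n$ be the partition into the fibers of $p_n$. These partitions are nested.

By~\eqref{e.ten} and a descending induction, $d^u(f^n(y),p_n(y))\leq10/9$. Conversely, assume that $d^u(f^n(y),z)\leq1/4$ for some $z\in\Sigma_n$. If $n=N$, then $p_n(y)=z$. If $n<N$, the point $f^{-1}(p_{n+1}(y))$ is within distance $1/4+1/9<1/2$ of $z$, so again $p_n(y)=z$.
\end{proof}

For $Q\in\cQ_n$ and $k\leq n$, the $d^u$-diameter of $f^k(Q)$ is at most $4\cdot10^{k-n}$. Lemma~\ref{l.distortion} thus gives a constant $C_0\geq1$, independent of the leaf and of the filtration, such that
\begin{equation}\label{e.atom}
|S_n(y)-S_n(y')|\leq C_0\quad\text{and}\quad J^u_n(y)\leq C_0J^u_n(y')\qquad\text{for } y,y'\in Q\in\cQ_n.
\end{equation}

\section{Volume estimate for orbits with weak center expansion}\label{s.volume}

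This section compares the strong unstable leaves with a cu-disc.

\begin{Proposition}\label{p.volume}
Let $\Delta$ be a cu-disc and $y_0\in\Lambda$ be a point such that $\cF^s(y_0)$ meets the interior of $\Delta$. There are a neighborhood $V$ of $y_0$ in $\Lambda$ and constants $r_0,C_1>0$ with the following property. For every strong unstable ball $W\subset V$ of radius at most $r_0$, and all $A\geq0$, $D\geq1$ and $n\geq C_1(1+\log D)$,
$$\Leb^u\big\{y\in W:\ \tau_A(y)>n,\ Z_n(y)\leq D\big\}\leq C_1\,D\,\Leb_\Delta\{\tau_{A+C_1}>n\}.$$
\end{Proposition}

The bound is linear in $D$, and this will be essential in Section~\ref{s.growth}.

\subsection{Balls with bounded distortion}

The next lemma is Schwartz's argument~\cite{Sc} in our setting.

\begin{Lemma}\label{l.ball}
Let $\Delta$ be a cu-disc and $\rho>0$. There is $c_0>0$ with the following property. Let $z\in\Delta$ be at distance at least $\rho$ from $\partial\Delta$, let $n\geq0$, and let $0<s\leq c_0\,e^{S_n(z)}/Z_n(z)$. Let $B\subset\Delta$ be the preimage under $f^n$ of the open ball of radius $s$ about $f^n(z)$ in $f^n(\Delta)$. Then
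$$\sum_{k=0}^nd(f^k(w),f^k(z))\leq C\,s\,Z_n(z)\,e^{-S_n(z)}\leq1\quad\text{for every } w\in B,$$
and $\Leb_\Delta(B)\geq C^{-1}s^{u+1}/J^{cu}_n(z)$.
\end{Lemma}

\begin{proof}
Let $\gamma\colon[0,1]\to f^n(\Delta)$ be a $C^1$ path of length less than $s$ starting at $f^n(z)$. Let $\ell(t)$ be the sum of the lengths of the paths $f^{k-n}\circ\gamma|_{[0,t]}$ for $0\leq k\leq n$. If $\ell(t)\leq1$, then (P3) and Lemma~\ref{l.distortion} show that the $k$-th of these paths has length at most $Cs\,e^{S_k(z)-S_n(z)}$. Hence
$$\ell(t)\leq C\,s\,Z_n(z)\,e^{-S_n(z)}\leq Cc_0\leq\tfrac12\min(1,\rho),$$
provided $c_0$ is small. Since $\ell$ is continuous and $\ell(0)=0$, this holds for $t=1$, which proves the first assertion.

It also shows that $B$ stays at distance at least $\rho/2$ from $\partial\Delta$. So the ball $f^n(B)$ does not reach the boundary of $f^n(\Delta)$. It is uniformly transverse to $E^{ss}$, and its radius $s\leq c_0$ is small. In a chart, its projection along $E^{ss}(f^n(z))$ therefore covers a ball of radius $s/C$, and its volume is at least $C^{-1}s^{u+1}$. By (P3) and Lemma~\ref{l.distortion}, the Jacobian of $f^n$ on $B$ is at most $CJ^{cu}_n(z)$.
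\end{proof}

\subsection{Proof of Proposition~\ref{p.volume}}

\paragraph{Preliminary choices.}
By transversality, there are $R,\rho>0$ and a neighborhood $V$ of $y_0$ in $\Lambda$ such that, for each $y\in V$, the disc $\cF^s_R(y)$ contains a point $z(y)\in\Delta$ at distance at least $\rho$ from $\partial\Delta$.

Choose $\delta>0$ such that $d^u\leq2d$ for any two points of a strong unstable leaf with $d^u\leq2\delta\sup\|Df\|$. By Corollary~\ref{c.stable}, there is $k_0$ such that $d(f^k(y),f^k(z(y)))\leq\delta/4$ for all $k\geq k_0$ and $y\in V$. Choose $r_0$ so that the images under $f^k$, $k\leq k_0$, of any strong unstable ball of radius $r_0$ have $d^u$-diameter at most $2\delta$.

\paragraph{The sets $B(y)$.}
Let $Y=\{y\in W:\tau_A(y)>n,\ Z_n(y)\leq D\}$. For $y\in Y$ we put
$$s(y)=c_1\,e^{S_n(y)}/D\leq c_1,$$
where $c_1>0$ is a small constant. By Corollary~\ref{c.stable},
$$s(y)\,Z_n(z(y))\,e^{-S_n(z(y))}\leq Cc_1.$$
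So, if $c_1$ is small, Lemma~\ref{l.ball} applies to $z(y)$ and $s(y)$. It gives a set $B(y)\subset\Delta$ whose points stay $\delta/4$-close to the orbit of $z(y)$ up to time $n$.

By Lemma~\ref{l.distortion} and Corollary~\ref{c.stable}, every $w\in B(y)$ satisfies $S_k(w)\leq S_k(y)+C$ for $k\leq n$. Using also $J^{cu}_n=J^u_ne^{S_n}$, we get
\begin{equation}\label{e.By}
B(y)\subset\{\tau_{A+C}>n\},\qquad\Leb_\Delta(B(y))\geq\frac{1}{CD}\cdot\frac{s(y)^u}{J^u_n(y)}.
\end{equation}
If $C_1$ is large, the assumption $n\geq C_1(1+\log D)$ implies $n\geq k_0$ and, by Corollary~\ref{c.stable},
\begin{equation}\label{e.close}
d(f^n(y),f^n(z(y)))\leq C\theta^ne^{S_n(y)}\leq s(y).
\end{equation}

\begin{Claim}
If $y,y'\in Y$ and $B(y)\cap B(y')\neq\emptyset$, then
$$d^u(f^n(y),f^n(y'))\leq4(s(y)+s(y')).$$
\end{Claim}

\begin{proof}
Going through $z(y)$, a common point of the two sets, and $z(y')$, we get $d(f^k(y),f^k(y'))\leq\delta$ for $k_0\leq k\leq n$. At time $k_0$, the $d^u$-distance between the two orbits is at most $2\delta$. By the choice of $\delta$ and by induction, $d^u\leq2d\leq2\delta$ at each time from $k_0$ to $n$. At time $n$, the same chain of points and~\eqref{e.close} give $d(f^n(y),f^n(y'))\leq2s(y)+2s(y')$.
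\end{proof}

\paragraph{The covering argument.}
Vitali's lemma gives countably many points $y_i\in Y$ such that the balls $\cF^u_{5s(y_i)}(f^n(y_i))$ are pairwise disjoint and the balls $\cF^u_{25s(y_i)}(f^n(y_i))$ cover $f^n(Y)$. By the claim, the sets $B(y_i)$ are pairwise disjoint.

The backward iterates of these strong unstable balls shrink exponentially. So, by Lemma~\ref{l.distortion}, the function $J^u_n$ is comparable to $J^u_n(y_i)$ on the preimage of the $i$-th ball. With~\eqref{e.By}, this gives
$$\Leb^u(Y)\leq C\sum_i\frac{s(y_i)^u}{J^u_n(y_i)}\leq CD\sum_i\Leb_\Delta(B(y_i))\leq CD\,\Leb_\Delta\{\tau_{A+C}>n\}.$$
This proves the proposition. \qed

\section{Growth of the center derivative: Proof of Theorem~\ref{thm.B}}\label{s.growth}

\subsection{A localized statement}

\begin{Definition}
A cu-disc $\Delta$ has \emph{integrable expansion} if $\int\tau_A\,d\Leb_\Delta<\infty$ for every $A\geq0$. We denote by $\cO$ the set of points $y\in\Lambda$ such that $\cF^s(y)$ meets the interior of a cu-disc with integrable expansion.
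\end{Definition}

By transversality, $\cO$ is open in $\Lambda$. If $\Phi$ bounds $|\varphi|$ on $\Delta\cup f^{-1}(\Delta)$, then $\tau_A\circ f^{\pm1}\leq\tau_{A+\Phi}+1$ on $\Delta$. So integrable expansion passes from $\Delta$ to $f^{\pm1}(\Delta)$, and $\cO$ is invariant. The main result of this section is the following.

\begin{TheoremBprime}
Let $K\subset\Lambda$ be a u-laminated set such that every strong unstable leaf of $K$ meets $\cO$. Then every Gibbs u-state supported on $K$ has positive center exponent.
\end{TheoremBprime}

A disc with integrable expansion for $f$ has the same property for each iterate $f^q$, because $|S_n-S_{n'}|$ is bounded on $X$ when $|n-n'|\leq q$. Moreover, a Gibbs u-state of $f$ is a Gibbs u-state of $f^q$. To prove Theorem~B', we may thus replace $f$ by an iterate and assume~\eqref{e.ten}. We set $\Phi=\max_\Lambda|\varphi|$.

\begin{Lemma}\label{l.entry}
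There are $r_1,C_1>0$ and finitely many cu-discs $\Delta_j$ with integrable expansion which have the following property. For every $y\in K$ there is $y'\in\cF^u_{1/4}(y)$ such that the inequality of Proposition~\ref{p.volume} holds for $W=\cF^u_{r_1}(y')$ and for one of the discs $\Delta_j$.
\end{Lemma}

\begin{proof}
Since $K$ is compact and $\cO$ is open, there is $R$ such that every ball $\cF^u_R(y)$, $y\in K$, meets $\cO$. The set $\cO$ is invariant, and a large iterate of $\cF^u_{1/8}(y)$ contains a ball of radius $R$. So each ball $\cF^u_{1/8}(y)$, $y\in K$, contains a point $y_0\in\cO$.

Apply Proposition~\ref{p.volume} to $y_0$. For every $\tilde y\in K$ close to $y$, the ball $\cF^u_{1/4}(\tilde y)$ contains a point $y'$ close to $y_0$, and a strong unstable ball about $y'$ of fixed radius lies in $V$. We conclude by the compactness of $K$.
\end{proof}

\subsection{A stopping time with positive gain}

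Given a filtration $(\cQ_n)$ and an atom $Q\in\cQ_0$, a \emph{stopping time} is an integer valued function $T$ on $Q$ such that each set $\{T=n\}$ is a union of atoms of $\cQ_n$. A probability measure on $Q$ is \emph{regular} if it has a density with respect to $\Leb^u$ whose supremum is at most $C_0$ times its infimum. The densities of regular measures are uniformly bounded away from $0$ and $\infty$.

\begin{Proposition}\label{p.stopping}
There is $N_1\geq1$ with the following property. Consider a leaf of $K$, a filtration of length at least $N_1$ on it, an atom $Q\in\cQ_0$, and a regular measure $m$ on $Q$. Then there is a stopping time $T\colon Q\to\{1,\dots,N_1\}$ such that
$$\int S_{T(y)}(y)\,dm(y)\geq1.$$
\end{Proposition}

\begin{proof}
The constants $L,p,A,D,N_1$ are chosen in this order, and independently of the leaf, the filtration, $Q$ and $m$.

\paragraph{Choice of $L$, $p$ and $A$.}
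Fix $L\geq1$ with $4\cdot10^{-L}<r_1$. The atom $Q$ contains a ball of radius $1/4$, hence a point $y'$ given by Lemma~\ref{l.entry}. Let $Q'\subset Q$ be the atom of $\cQ_L$ containing $y'$. Then $Q'\subset\cF^u_{r_1}(y')$. Since $f^L(Q')$ contains a ball of radius $1/4$, one has $m(Q')\geq p$ for a uniform constant $p>0$. We fix $A\geq\Phi L$ such that
\begin{equation}\label{e.A}
p\,(A-C_0)\geq2+\Phi L.
\end{equation}
On $Q\setminus Q'$ we set $T=L$. It remains to define $T$ on $Q'$.

\paragraph{The orbits that survive.}
Let $\widehat S_n(y)$ be the supremum of $S_n$ on the atom of $\cQ_n$ containing $y$. By~\eqref{e.atom}, $S_n\leq\widehat S_n\leq S_n+C_0$. For $L-1\leq n\leq N_1$, we define
$$\widehat Z_n=\sum_{k=L}^ne^{\widehat S_k},\qquad Y_n=\big\{y\in Q':\ \widehat Z_n(y)<D\ \text{ and }\ \widehat S_k(y)<A\text{ for } L\leq k\leq n\big\}.$$
In particular $\widehat Z_{L-1}=0$ and $Y_{L-1}=Q'$. We will take $D\geq Le^A$. Every $y\in Y_n$ then satisfies $\tau_A(y)>n$ and $Z_n(y)\leq2D$. Lemma~\ref{l.entry} gives
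\begin{equation}\label{e.survive}
m(Y_n)\leq C\,D\,a_n\qquad\text{for } n\geq n_D:=C_1(1+\log2D),
\end{equation}
where $a_n=\max_j\Leb_{\Delta_j}\{\tau_{A+C_1}>n\}$. The sequence $(a_n)$ does not depend on $D$. It is non-increasing, and it is summable because the discs $\Delta_j$ have integrable expansion.

\paragraph{A random threshold.}
For $t\in(0,D]$ and $y\in Q'$, let $T^t(y)$ be the first integer $n\geq L$ such that
$$\widehat S_n(y)\geq A,\quad\text{or}\quad\widehat Z_n(y)\geq t,\quad\text{or}\quad n=N_1.$$
Each set $\{T^t=n\}$ is a union of atoms of $\cQ_n$, and it is contained in $Y_{n-1}$.

Fix $y$ and $n<N_1$. If $T^t(y)=n$ and $\widehat S_n(y)<A$, then $t$ belongs to the interval $(\widehat Z_{n-1}(y),\widehat Z_n(y)]$, whose length is $e^{\widehat S_n(y)}$. Since $(A-s)^+e^s\leq e^A$ for every real number $s$, we obtain
$$\frac1D\int_0^D\big(A-\widehat S_{T^t(y)}(y)\big)^+dt\leq\frac{e^A}{D}\sum_{n=L}^{N_1-1}\mathbf 1_{Y_{n-1}}(y)+(A+\Phi N_1)\,\mathbf 1_{Y_{N_1-1}}(y).$$
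The last term accounts for the case $T^t(y)=N_1$.

\paragraph{Choice of $D$ and $N_1$.}
By~\eqref{e.survive}, the integral over $Q'$ of the first term on the right is at most
$$e^A\Big(\frac{n_D+1}{D}+C\sum_{n\geq n_D}a_n\Big).$$
This tends to $0$ as $D\to\infty$, and we fix $D\geq Le^A$ so that it is at most $1/2$. For $N_1\geq n_D+1$, the integral of the second term is at most $C\,D\,(A+\Phi N_1)\,a_{N_1-1}$. Since $(a_n)$ is non-increasing and summable, $na_n\to0$. We fix $N_1>\max(L,n_D+1)$ so that this bound is also at most $1/2$.

By Fubini's theorem, there is a value of $t$ such that
$$\int_{Q'}\big(A-\widehat S_{T^t}\big)^+dm\leq1.$$
We set $T=T^t$ on $Q'$. Then, by~\eqref{e.A},
$$\int S_T\,dm\geq(A-C_0)\,m(Q')-1-\Phi L\geq1.\qedhere$$
\end{proof}

\subsection{Proof of Theorem B'}

Consider a leaf of $K$, a filtration of length $N\geq N_1$ on it, an atom $Q\in\cQ_0$, and the normalized volume $m$ on $Q$. We define stopping times $0=\sigma_0\leq\sigma_1\leq\dots\leq N$ inductively. Let $P\in\cQ_n$ be an atom on which $\sigma_i=n$.
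\begin{itemize}
\item If $n>N-N_1$, we set $\sigma_{i+1}=\sigma_i$ on $P$.
\item Otherwise, the partitions $f^n(\cQ_{n+j})$, $0\leq j\leq N-n$, form a filtration of length at least $N_1$. By~\eqref{e.atom}, the image under $f^n$ of the normalized volume on $P$ is regular. Proposition~\ref{p.stopping} gives a stopping time $T$ on $f^n(P)$, and we set $\sigma_{i+1}=n+T\circ f^n$ on $P$.
\end{itemize}
Summing over the atoms $P$, we get
$$\int(S_{\sigma_{i+1}}-S_{\sigma_i})\,dm\geq m\{\sigma_i\leq N-N_1\}.$$
Since $\sigma_i\leq iN_1$, the right-hand side equals $1$ for $i<\lfloor N/N_1\rfloor$. Since $\sigma_N>N-N_1$, one has $|S_N-S_{\sigma_N}|\leq\Phi N_1$. Hence
\begin{equation}\label{e.linear}
\int S_N\,dm\geq\lfloor N/N_1\rfloor-\Phi N_1.
\end{equation}

Now let $\mu$ be an ergodic Gibbs u-state on $K$. By (G1), there is $y\in K$ such that $S_N/N\to\lambda^c(\mu)$ almost everywhere on $\cF^u_4(y)$. The convergence is bounded, so it also holds in $L^1$. For each $N$, choose a filtration of length $N$ on $\cF^u(y)$ by Lemma~\ref{l.filtration}, and apply~\eqref{e.linear} to the atom of $\cQ_0$ containing $y$. This atom lies in $\cF^u_4(y)$, and its volume is bounded below independently of $N$. Dividing by $N$ and letting $N\to\infty$ gives $\lambda^c(\mu)\geq1/N_1$. By the ergodic decomposition, the same bound holds for every Gibbs u-state on $K$. \qed

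\subsection{Proof of Theorem~\ref{thm.B}}

$(1)\Rightarrow(2)$. Let $y\in\Lambda$. In a chart, foliate a small neighborhood of $y$ by parallel cu-discs. By Fubini's theorem, almost every one of them has integrable expansion, since it is enough to consider integer values of $A$. The discs that pass close enough to $y$ meet $\cF^s(y)$ in their interior. So $\cO=\Lambda$, and Theorem~B' applies to $K=\Lambda$.

$(2)\Rightarrow(3)$. By compactness, the exponents $\lambda^c(\mu)$, $\mu\in\cG^u$, have a positive lower bound. Apply (G4) to $\cG^u$ and to a continuous function equal to $-\varphi$ on $\overline U$, and use (P2).

$(3)\Rightarrow(1)$. For each $a$, the volume of $\{T_a>n\}\cap U$ decays exponentially with $n$. \qed

\section{Minimal attractors: Proofs of Theorems~\ref{thm.A} and~\ref{thm.C} and of Corollary~\ref{c.mostly}}\label{s.minimal}

\subsection{Unstable manifolds of expanding SRB measures}

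The next proposition is a form of Kac's lemma.

\begin{Proposition}\label{p.kac}
Let $\nu$ be an expanding SRB measure. For $\nu$-almost every $x$, every cu-disc contained in $W^u(x)$ has integrable expansion. In particular, $\cO\neq\emptyset$.
\end{Proposition}

\begin{proof}
Let $\chi=\lambda^c(\nu)/2$. For each integer $b\geq0$, set
$$H_b=\big\{z\in\Lambda:\ S_k(f^{-k}(z))\geq\chi k-b\ \text{ for all } k\geq0\big\}.$$
Fix $A$ and $b$, and let $G_n=H_b\cap\{\tau_A>n\}$. Suppose that a point $w$ belongs to both $f^n(G_n)$ and $f^{n'}(G_{n'})$, with $n<n'$. Since $f^{-n}(w)\in H_b$ and $\tau_A(f^{-n'}(w))>n'$, one has
$$\chi\,(n'-n)-b\leq S_{n'-n}(f^{-n'}(w))\leq A.$$
So each point belongs to at most $1+(A+b)/\chi$ of the sets $f^n(G_n)$. As $\nu$ is an invariant probability measure,
$$\int_{H_b}\tau_A\,d\nu=\sum_{n\geq0}\nu(f^n(G_n))\leq1+\frac{A+b}{\chi}.$$

Hence, for $\nu$-almost every $x$ and all integers $A,b,m\geq0$, the function $\mathbf 1_{H_b}\tau_A$ is integrable for the conditional measure of $\nu$ on the atom of $f^m\xi$ containing $x$. We may also assume that $x$ satisfies (S2) and that $S_k(f^{-k}(x))/k\to2\chi$.

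Let $\Delta\subset W^u(x)$ be a cu-disc. The backward orbits of its points converge uniformly to the backward orbit of $x$, so $\Delta\subset H_b$ for some $b$. By (S2), $\Delta$ lies in the atom of $f^m\xi$ containing $x$ for some $m$, and the conditional density is bounded below on $\Delta$. Therefore $\tau_A$ is integrable for $\Leb_\Delta$.
\end{proof}

\begin{Corollary}\label{c.srb}
If $\Lambda$ is u-minimal and carries an expanding SRB measure, then $\lambda_{\min}>0$.
\end{Corollary}

\begin{proof}
The points of $\Lambda$ whose strong unstable leaf avoids $\cO$ form a compact invariant union of leaves. By Proposition~\ref{p.kac}, it is a proper subset of $\Lambda$, so it is empty. Theorem~B' then applies to $K=\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.A}}

We prove that $\mu\mapsto\lambda^c(\mu)$ is constant on $\cG$, and that $\cG$ is a single measure when $\lambda_{\min}\neq0$. By (G3) and (P2), this gives the assertions about $\lambda^c(x)$ and about the basins.

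\paragraph{The case $\lambda_{\min}<0$.}
We recall the argument of~\cite{BV}. There is an ergodic $\mu\in\cG^u$ with $\lambda^c(\mu)<0$. Its Pesin stable manifolds are tangent to $E^{cs}$ and form an absolutely continuous lamination. So there is a non-empty open set $V\subset\Lambda$ such that every strong unstable leaf through $V$ meets the basin of $\mu$ in a set of positive volume in the leaf. By u-minimality, any ergodic $\mu'\in\cG^u$ has support $\Lambda$, and so gives positive measure to $V$. By (G1), the basins of $\mu$ and $\mu'$ intersect. Thus $\cG=\cG^u=\{\mu\}$.

\paragraph{The elements of $\cG$ when $\lambda_{\min}\geq0$.}
Let $\mu\in\cG$. Almost every ergodic component $\nu$ of $\mu$ is a Gibbs u-state, so $\lambda^c(\nu)\geq0$. Ruelle's inequality gives $h_\nu(f)\leq\int\log J^{cu}_1\,d\nu$. Since $\mu\in\cG^{cu}$, equality holds for almost every component. By (S1), almost every component of $\mu$ either has zero center exponent or is an expanding SRB measure.

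\paragraph{The case $\lambda_{\min}=0$.}
By Corollary~\ref{c.srb}, there is no expanding SRB measure. So almost every ergodic component of every $\mu\in\cG$ has zero center exponent.

\paragraph{The case $\lambda_{\min}>0$.}
Almost every ergodic component of every $\mu\in\cG$ is an expanding SRB measure, and $\cG\neq\emptyset$ by (G3). It remains to see that any two expanding SRB measures $\nu,\nu'$ coincide. Both are Gibbs u-states, so both have support $\Lambda$. The open invariant sets $O(\nu)$ and $O(\nu')$ of (S3) meet $\Lambda$. They thus have positive $\nu$-measure, and full $\nu$-measure by ergodicity. Their intersection is a non-empty open set, so the two basins intersect and $\nu=\nu'$. \qed

\subsection{Proof of Corollary~\ref{c.mostly}}

By~\cite[Theorem A]{CYZ}, there is an ergodic physical measure $\nu$ with $\lambda^c(\nu)>0$. By (G3), Ruelle's inequality and (S1), it is an expanding SRB measure. If the strong unstable foliation is minimal, we apply Corollary~\ref{c.srb}. If the strong stable foliation is minimal, we note that $\cO$ is an open union of strong stable leaves, and is non-empty by Proposition~\ref{p.kac}. So $\cO=M$, and Theorem~B' applies to $K=M$. \qed

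\subsection{Proof of Theorem~\ref{thm.C}}

We have seen in the proof of Theorem~\ref{thm.A} that $\int\varphi\,d\mu=\lambda$ for every $\mu\in\cG$.

\paragraph{Large deviations.}
Fix an attracting neighborhood $U$, and extend $\varphi|_{\overline U}$ continuously to $M$. Let $\cV$ be the set of probability measures $\mu$ on $M$ with $|\int\varphi\,d\mu-\lambda|<\e/2$. It is an open neighborhood of $\cG$.

A probability measure $\mu\notin\cV$ lies outside one of the two compact convex sets $\cG^u$ and $\cG^{cu}$, which we call $\cK$. By the Hahn--Banach theorem, there are a continuous function $\psi$ and $\eta>0$ such that
$$\int\psi\,d\mu'\geq\max_{\nu\in\cK}\int\psi\,d\nu+\eta$$
for every $\mu'$ in a neighborhood of $\mu$. Finitely many of these neighborhoods cover the complement of $\cV$. By (G4), the volume of $\{x\in U:m_{x,n}\notin\cV\}$ decays exponentially. With (P2), this proves the first item.

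\paragraph{Continuity.}
Assume that $\Lambda=M$. Every $C^1$ diffeomorphism $g$ close to $f$ is partially hyperbolic with one-dimensional center, and its bundles depend continuously on $g$. As in~\cite{CYZ,HYY}, the set $\cG^u(g)$ is then defined by the entropy formula along the strong unstable foliation; for the $C^2$ diffeomorphism $f$ this gives the same set as before. Property (G3) holds for $g$, with $\cG(g)=\cG^u(g)\cap\cG^{cu}(g)$.

The set $\cG^u(g)$ varies upper semi-continuously with $g$ in the $C^1$ topology~\cite[Proposition 3.5]{HYY}. So does $\cG^{cu}(g)$, because $h_\mu(g)$ is upper semi-continuous in the pair $(g,\mu)$ away from homoclinic tangencies~\cite{LVY}. Therefore, for $g$ close to $f$, the set $\cG(g)$ lies in an arbitrarily small neighborhood of $\cG$. It follows that
$$\Big|\int\log\|Dg|_{E^c_g}\|\,d\mu-\lambda\Big|<\e\quad\text{for every }\mu\in\cG(g),$$
and (G3) applied to $g$ gives the second item. \qed

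\end{document}
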